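\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\asi}{\mathsf{asi}}
\newcommand{\asdim}{\mathsf{asdim}}
\newcommand{\asdimB}{\mathsf{asdim}_{\mathsf{B}}}
\newcommand{\dimB}{\mathsf{dim}_{\mathsf{B}}}
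\newcommand{\Run}{\mathsf{Run}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Borel toast beyond finite asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a Borel graph of growth $\exp(O(r^\gamma))$ for some $\gamma<1$. We prove that $G$ has a Borel toast, so its asymptotic separation index is at most $1$. For graphs of polynomial growth this is due to Bernshteyn and Yu. We obtain the same conclusion for all Borel actions of finitely generated metabelian groups and of finitely generated amenable linear groups. These results are instances of a theorem about bounded degree graphs whose Borel dimension grows polynomially with polynomial control. For such graphs, it confirms a conjecture of Greb\'ik, Marks, Rozho\v{n}, and Shinko in a stronger form.
\end{abstract}

\maketitle

\section{Introduction}

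Many constructions in Borel combinatorics start by cutting an infinite graph into finite pieces that can be handled one at a time. This paper gives a new sufficient condition for such a cutting to exist.

A \emph{Borel graph} $G$ has a standard Borel space $V(G)$ as its vertex set and a Borel adjacency relation. We write $\dist_G$ for the path metric, which is infinite between different components. The closed $r$-neighborhoods of a vertex $x$ and of a set $A$ are denoted by $B_G(x,r)$ and $B_G(A,r)$. Diameters are measured in $\dist_G$, and the subscript is dropped when the graph is clear. The graph $G^R$ joins distinct vertices at distance at most $R$. A family of finite subsets of $V(G)$ is \emph{Borel} if it is Borel in the standard Borel space of all such subsets. We say that $G$ has \emph{growth $\exp(O(r^\gamma))$} if there is $n$ with $|B(x,r)|\leq\exp(nr^\gamma)$ for all $x\in V(G)$ and $r\geq1$.

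One way to formalize cutting into finite pieces is due to Conley, Jackson, Marks, Seward, and Tucker-Drob \cite{Dimension}.

\begin{defn}[Asymptotic separation index]
Let $G$ be a locally finite Borel graph. Its \emph{asymptotic separation index} $\asi(G)$ is the least $d\in\N\cup\{\infty\}$ such that, for each $R\in\N$, one can cover $V(G)$ by Borel sets $U_0,\ldots,U_d$ so that all components of the graphs $G^R[U_i]$ are finite. If we also ask that these components have diameter bounded in terms of $R$, we get the \emph{Borel asymptotic dimension} $\asdimB(G)$. If we then drop the requirement that the sets be Borel, we get the \emph{asymptotic dimension} $\asdim(G)$.
\end{defn}

The condition $\asi(G)\leq1$ has many consequences; see \cite{BW,BBW}. We record two of them. Here $\chi$ and $\chi_{\mathsf B}$ are the ordinary and the Borel chromatic number.

\begin{theo}[{Conley--Jackson--Marks--Seward--Tucker-Drob \cite[\S4 and \S8]{Dimension}}]\label{theo:CJMST}
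If $G$ is a locally finite Borel graph with $\asi(G)\leq1$, then $\asdimB(G)=\asdim(G)$ and $\chi_{\mathsf B}(G)\leq2\chi(G)-1$.
\end{theo}

A more rigid structure goes back to Conley and Miller \cite{CM} and to Gao, Jackson, Krohne, and Seward \cite{GJKS}. It is used, for example, in the Borel circle squaring theorem of Marks and Unger \cite{MU}.

\begin{defn}[Toast]
Let $G$ be a locally finite Borel graph and let $r\geq1$. An \emph{$r$-toast} for $G$ is a Borel family $\cT$ of nonempty subsets of $V(G)$ of finite diameter such that:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} every ball of finite radius is contained in a member of $\cT$;
\item\label{T2} distinct $T,T'\in\cT$ satisfy $\dist(T,T')>r$, or $B(T,r)\subseteq T'$, or $B(T',r)\subseteq T$.
\end{enumerate}
We say that $G$ \emph{has toast} if it has an $r$-toast for every $r\geq1$.
\end{defn}

A graph with toast satisfies $\asi(G)\leq1$. It is also \emph{hyperfinite}, meaning that its connectedness relation is an increasing union of Borel equivalence relations with finite classes (see Proposition~\ref{prop:toast}). Hyperfiniteness alone is strictly weaker than having toast. Indeed, there are hyperfinite bounded degree Borel forests of arbitrarily large Borel chromatic number \cite{Hyperfiniteness}, and Theorem~\ref{theo:CJMST} shows that these have no toast.

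Our starting point is the following result.

\begin{theo}[{Bernshteyn--Yu \cite{BY1}, \cite[Corollary 3.4]{BY2}}]\label{theo:BY}
A Borel graph of polynomial growth has toast. In particular, its asymptotic separation index is at most $1$.
\end{theo}

The bound on $\asi$ is the main tool in the key lemma of \cite{BY2}, which leads to Borel embeddings into grids of asymptotically optimal dimension. It is obtained by first proving that $\asdimB(G)<\infty$. That route is closed for Grigorchuk's group and for $\Z\wr\Z$, both of which have infinite asymptotic dimension. To our knowledge, there has been no example of a finitely generated group of infinite asymptotic dimension all of whose free Borel actions have finite asymptotic separation index. Bernshteyn, Bowen, and Weilacher \cite[\S5]{BBW} record as open the question of whether subexponential growth implies $\asi(G)<\infty$.

For the weaker property of hyperfiniteness, Greb\'ik, Marks, Rozho\v{n}, and Shinko \cite{GMRS} recently went past polynomial growth. They use a Borel version of the dimension growth function of Dranishnikov and Sapir \cite{DS}. Let $\dimB(s,d)$ be the least $m$ such that $V(G)$ is covered by $m+1$ Borel families, each consisting of sets of diameter at most $d$ at pairwise distances greater than $s$.

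\begin{theo}[{Greb\'ik--Marks--Rozho\v{n}--Shinko \cite[Theorems A and C]{GMRS}}]\label{theo:GMRS}
A locally finite Borel graph is hyperfinite in each of the following cases:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item it has growth $\exp(O(r^\gamma))$, where $\gamma\approx0.1523$ is the real root of $(1-\gamma)^3=4\gamma$;
\item $\dimB(s,Cs^a)=O(s^b)$ for some $C>0$, $a\geq1$, and $b\geq0$ with $ab\leq1/4$.
\end{enumerate}
\end{theo}

Their theorems also cover increasing unions, and they report that Yu has announced an improvement of the exponent to $3-2\sqrt2\approx0.1716$. They conjecture that subexponential Borel dimension growth implies hyperfiniteness \cite[Conjecture F(2)]{GMRS}, and they single out the case of polynomial growth with polynomial control. It will be convenient to phrase this hypothesis in terms of partitions.

\begin{defn}[Polynomial decomposability]\label{defn:dec}
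An \emph{$(s,t)$-decomposition} of a locally finite Borel graph $G$ is a Borel partition of $V(G)$ into sets of diameter at most $t$ such that every ball of radius $s$ meets at most $t$ of them. We call $G$ \emph{polynomially decomposable} if it has bounded degree and, for some integer $a\geq1$, it has an $(s,s^a)$-decomposition for every integer $s\geq2$.
\end{defn}

A bounded degree graph with $\dimB(s,Cs^a)=O(s^b)$ is polynomially decomposable, whatever the values of $a$ and $b$. To see this, take a cover witnessing the bound at separation $2s$ and remove the overlaps. Our main result thus removes the restriction $ab\leq1/4$ for bounded degree graphs, and it strengthens the conclusion from hyperfiniteness to toast.

\begin{theo}[Main result: toast from polynomial decompositions]\label{theo:main}
Every polynomially decomposable Borel graph $G$ has toast. Consequently, $\asi(G)\leq1$ and $G$ is hyperfinite.
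\end{theo}

The first application extends Theorem~\ref{theo:BY} to every stretched exponential growth bound.

\begin{corl}[Intermediate growth]\label{corl:growth}
If a Borel graph $G$ has growth $\exp(O(r^\gamma))$ for some $\gamma<1$, then $G$ is polynomially decomposable. Hence $G$ has toast and $\asi(G)\leq1$.
\end{corl}

Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$. The \emph{Schreier graph} of a Borel action of $\Gamma$ joins $x$ to $\sigma\cdot x$ whenever $\sigma\in\Sigma$ and $\sigma\cdot x\neq x$. Corollary~\ref{corl:growth} applies to every Borel action of the first Grigorchuk group \cite{Grigorchuk}, whose growth is $\exp(r^{\alpha+o(1)})$ with $\alpha\approx0.7674$ \cite{EZ}. The second application concerns groups that may have exponential growth.

\begin{corl}[Metabelian and linear groups]\label{corl:groups}
Let $\Gamma$ be a finitely generated group with a nilpotent normal subgroup $N$ such that $\Gamma/N$ has polynomial growth. Then the Schreier graph $G$ of every Borel action of $\Gamma$, free or not, is polynomially decomposable. Hence $G$ has toast and $\asi(G)\leq1$. This holds in particular for all finitely generated metabelian groups and all finitely generated amenable linear groups.
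\end{corl}

By Theorem~\ref{theo:CJMST}, all the graphs above satisfy $\asdimB(G)=\asdim(G)$ and $\chi_{\mathsf B}(G)\leq2\chi(G)-1$. As a by-product, the two corollaries give a positive answer, for the groups they cover, to Weiss's question on the hyperfiniteness of actions of amenable groups \cite{Weiss}. This includes $\Z\wr\Z$ and the non-free actions of $\Z_2\wr\Z$, both listed as open in \cite{GMRS}. We do not settle the case of general subexponential growth; \S\ref{sec:further} explains where our method stops.

We now describe the proof. If $\asdim(G)=\infty$, then in any partition into uniformly bounded sets, some large ball meets many parts. We show that these exceptional balls can be placed so that no vertex is exceptional at all large scales.

\begin{lemma}[Key lemma]\label{lemma:key}
Let $G$ be a polynomially decomposable Borel graph. There is an integer $c\geq1$ with the following property. For every integer $\lambda\geq1$, there are integers $\rho_k$, $D_k$ and Borel partitions $\cQ_k$ of $V(G)$, indexed by $k\geq1$, such that:
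\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{key:scales} $\lambda\leq\rho_1$, and $\rho_k\leq D_k$ and $\lambda D_k\leq\rho_{k+1}$ for all $k$;
\item\label{key:diam} the members of $\cQ_k$ have diameter at most $D_k$;
\item\label{key:io} for every $x\in V(G)$, there are infinitely many $k$ such that $B(x,\rho_k)$ meets at most $c$ members of $\cQ_k$.
\end{enumerate}
\end{lemma}

The partitions $\cQ_k$ are limits of an infinite process in which sets are repainted again and again. Whenever too many colors accumulate somewhere at scale $k$, that place is repainted at scale $k-1$, which is smaller. This does nothing to repair the defect at scale $k$. Its purpose is to ensure that a vertex with a permanent defect at scale $k$ has its last repainting at scale $k-1$ \emph{later} than its last repainting at scale $k$. We prove that every place is repainted only finitely often at each scale. A vertex with defects at all large scales would then produce an infinite decreasing sequence of times.

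In \S\ref{sec:reduce} we derive Theorem~\ref{theo:main} from Lemma~\ref{lemma:key} by known techniques. The lemma is proved in \S\ref{sec:key} and the corollaries in \S\ref{sec:corl}. All constructions below consist of countably many steps, each making finitely many choices in a finite neighborhood. They are Borel by routine applications of the Luzin--Novikov theorem \cite[Theorem 18.10]{Kechris}; see \cite[\S5]{Pikhurko}. We also use the fact that a Borel graph of bounded degree has a Borel proper coloring with finitely many colors \cite[Proposition 4.6]{KST}.

\section{Proof of Theorem~\ref{theo:main} assuming Lemma~\ref{lemma:key}}\label{sec:reduce}

This section follows the strategy by which finite Borel asymptotic dimension is shown to imply $\asi\leq1$ in \cite[Theorem 4.8]{Dimension}. We give the details because our hypothesis is weaker. The first statement is standard.

\begin{prop}\label{prop:toast}
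If a locally finite Borel graph $G$ has toast, then $\asi(G)\leq1$ and $G$ is hyperfinite.
\end{prop}
\begin{proof}
Fix $R\geq1$ and a $3R$-toast $\cT$. Call $B(T,R)\setminus T$ the \emph{collar} of $T\in\cT$. Let $U_1$ be the union of all collars and let $U_0=V(G)\setminus U_1$. By \ref{T2}, collars of distinct members of $\cT$ are at distance greater than $R$. Hence each component of $G^R[U_1]$ lies in one collar and is finite. Every vertex lies in some $T\in\cT$, and a path in $G^R[U_0]$ that starts in $T$ cannot leave $T$. Hence the components of $G^R[U_0]$ are finite too.

Declare $x\mathrel{E_n}y$ if $x=y$ or some member of $\cT$ of size at most $n$ contains both $x$ and $y$. Members of $\cT$ are nested or disjoint, so the $E_n$ form an increasing sequence of Borel equivalence relations with finite classes. By \ref{T1}, their union is the connectedness relation of $G$.
\end{proof}

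\begin{lemma}\label{lemma:absorb}
Let $G$ be a locally finite Borel graph and let $r\geq1$. Let $\theta_k$ and $d_k$, for $k\geq1$, be integers with $r\leq\theta_1$, $\theta_k\leq d_k$, and $10d_k\leq\theta_{k+1}$. Suppose that $U_k\subseteq V(G)$ are Borel sets such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{abs:a} every component of $G^{10\theta_k}[U_k]$ has diameter at most $d_k$;
\item\label{abs:b} $\liminf_k\dist(x,U_k)<\infty$ for every $x\in V(G)$.
\end{enumerate}
Then $G$ has an $r$-toast.
\end{lemma}
\begin{proof}
By induction on $k$, we assign to each component $C$ of $G^{10\theta_k}[U_k]$ a set $C^*$ with
\begin{equation}\label{eq:sandwich}
B(C,\theta_k)\subseteq C^*\subseteq B(C,2\theta_k).
\end{equation}
Let $\cT_k$ be the family of these sets. By \eqref{eq:sandwich}, members of $\cT_k$ have diameter at most $5d_k$, and distinct members are at distance greater than $6\theta_k$.

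Given $C$, put $C_k=B(C,\theta_k)$. For $j=k-1,\ldots,1$, put
\[
C_j=C_{j+1}\cup\bigcup\{B(T,r):T\in\cT_j,\ \dist(T,C_{j+1})\leq\theta_j\},
\]
and let $C^*=C_1$. Since $\theta_j+5d_j+r\leq7d_j$, we have $C_j\subseteq B(C_{j+1},7d_j)$. Thus $C^*\subseteq B(C_j,e_j)$ for $1\leq j\leq k$, where $e_j=7\sum_{i<j}d_i$. Note that $e_j+r\leq\theta_j$. For $j=1$ this is an assumption, and for $j\geq2$ it follows from $e_j\leq8d_{j-1}$ and $r\leq d_{j-1}$. Taking $j=k$ gives \eqref{eq:sandwich}.

Consider any $T\in\cT_j$ with $j<k$. If $\dist(T,C_{j+1})\leq\theta_j$, then $B(T,r)\subseteq C^*$. Otherwise $\dist(T,C_j)>\theta_j$, because all other members of $\cT_j$ are at distance greater than $6\theta_j\geq\theta_j+r$ from $T$. In that case $\dist(T,C^*)>\theta_j-e_j\geq r$. Therefore $\cT=\bigcup_k\cT_k$ satisfies \ref{T2}.

Finally, given $x$ and $R$, condition \ref{abs:b} provides $k$ with $\dist(x,U_k)+R\leq\theta_k$. By \eqref{eq:sandwich}, a member of $\cT_k$ contains $B(x,R)$. This proves \ref{T1}.
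\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Fix $r\geq1$. Let $c$ be given by Lemma~\ref{lemma:key}, and apply that lemma with $\lambda=1000cr$. Put
\[
\theta_k=\lfloor\rho_k/(10c)\rfloor,\qquad \sigma_k=10\theta_k,\qquad d_k=3D_k.
\]
By \ref{key:scales}, the numbers $\theta_k$ and $d_k$ satisfy the inequalities required in Lemma~\ref{lemma:absorb}, and $c\sigma_k\leq\rho_k$.

Let $\cN_k(x,i)$ be the set of members of $\cQ_k$ that meet $B(x,i\sigma_k)$. For $0\leq i<c$, define
\[
U_{k,i}=\{x\in V(G):\cN_k(x,i)=\cN_k(x,i+1)\}.
\]
If $x,y\in U_{k,i}$ and $\dist(x,y)\leq\sigma_k$, then $\cN_k(x,i)\subseteq\cN_k(y,i+1)=\cN_k(y,i)$. By symmetry, $\cN_k(x,i)=\cN_k(y,i)$. So $\cN_k(\cdot,i)$ is constant on each component of $G^{\sigma_k}[U_{k,i}]$. Such a component therefore lies within distance $\rho_k$ of a single member of $\cQ_k$, and its diameter is at most $D_k+2\rho_k\leq d_k$.

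Suppose that $B(x,\rho_k)$ meets at most $c$ members of $\cQ_k$. Then the chain $\cN_k(x,0)\subseteq\cdots\subseteq\cN_k(x,c)$ starts with a set of size $1$ and ends with a set of size at most $c$. Hence $x\in U_{k,i}$ for some $i<c$. By \ref{key:io} and the pigeonhole principle, each vertex $x$ has an index $i<c$ with $\liminf_k\dist(x,U_{k,i})<\infty$. Let $X_i$ be the set of vertices whose least such index is $i$. The sets $X_i$ are Borel, and each is a union of components of $G$. It follows that the sets $U_k=\bigcup_{i<c}(U_{k,i}\cap X_i)$ satisfy \ref{abs:a} and \ref{abs:b}, so $G$ has an $r$-toast. The remaining assertions follow from Proposition~\ref{prop:toast}.
\end{proof}

\section{Proof of Lemma~\ref{lemma:key}}\label{sec:key}

\subsection{Choosing a radius}

Each repainting covers a neighborhood of a finite set, and the next lemma selects its radius. The lemma combines region growing, as used for low diameter decompositions \cite{AP,Bartal}, with the exponential potential of the multiplicative weights method \cite{AHK}.

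\begin{lemma}\label{lemma:radius}
Fix $c\geq1$, and let $K$ be an integer that is large enough in terms of $c$. Let $\cA$ be a nonempty finite set equipped with functions
\[
\delta\colon\cA\to\{1,\ldots,K^2+1\},\qquad u\colon\cA\to(0,1/K],\qquad w\colon\cA\to(0,\infty).
\]
For $1\leq j\leq K^2$ and $A\in\cA$, define
\[
z_j(A)=\begin{cases}-u(A)&\text{if }\delta(A)\leq j,\\ Ku(A)&\text{if }\delta(A)=j+1,\\ 0&\text{otherwise.}\end{cases}
\]
Then there is $j\in\{1,\ldots,K^2\}$ such that
\begin{equation}\label{eq:radius}
\sum_{A\in\cA}w(A)e^{z_j(A)}\leq(1+K^{-c})\sum_{A\in\cA}w(A).
\end{equation}
\end{lemma}
\begin{proof}
Let $W_j$ be the sum of $w(A)u(A)$ over all $A$ with $\delta(A)\leq j$, and let $W=W_{K^2+1}$. Note that $0<W\leq\sum_Aw(A)$. We have $e^z\leq1+2z$ for $z\in[0,1]$ and $e^z\leq1+z/2$ for $z\in[-1,0]$. Hence
\[
\sum_{A\in\cA}w(A)\big(e^{z_j(A)}-1\big)\leq2K(W_{j+1}-W_j)-\frac{W_j}{2}.
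\]
If \eqref{eq:radius} fails for every $j$, then the right-hand side always exceeds $K^{-c}W$, that is,
\[
W_{j+1}>\Big(1+\frac1{4K}\Big)W_j+\frac{W}{2K^{c+1}}\qquad\text{for all }1\leq j\leq K^2.
\]
This gives $W_2>W/(2K^{c+1})$, and then
\[
W>\Big(1+\frac1{4K}\Big)^{K^2-1}\frac{W}{2K^{c+1}},
\]
which is false for all large $K$.
\end{proof}

\subsection{Blocks and counters}

For the rest of this section, $G$ is a polynomially decomposable Borel graph of maximum degree $\Delta$, and $a$ is as in Definition~\ref{defn:dec}. Set
\[
b=a+4,\qquad c=(2a+2)b^2.
\]
Given $\lambda$, fix an integer $s_0$ that is large enough in terms of $a$, $\Delta$, and $\lambda$. For $k\geq1$, define
\[
s_k=s_{k-1}^b,\qquad K_k=s_{k-1},\qquad \rho_k=s_{k-1}^{a+1},\qquad D_k=3s_k^a.
\]
Then \ref{key:scales} holds, and Lemma~\ref{lemma:radius} applies with $K=K_k$ for every $k\geq1$. For each $k\geq0$, fix an $(s_k,s_k^a)$-decomposition $\cP_k$ of $G$. Its members are the \emph{blocks of level $k$}. Blocks of different levels are regarded as distinct objects, and we do not assume that the partitions are nested.

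Let $k\geq1$. For $A\in\cP_{k-1}$, write $A^+=B(A,\rho_k)$. This set has diameter at most $3\rho_k$. For $S\in\cP_k$ and $1\leq j\leq K_k^2+1$, write
\[
S[j]=B(S,3j\rho_k).
\]
Since $3(K_k^2+1)\rho_k\leq6s_{k-1}^{a+3}\leq s_k$, all these sets are contained in $B(S,s_k)$. We say that $S$ \emph{watches} $A\in\cP_{k-1}$ if $A^+\subseteq S[K_k^2+1]$. In that case, $\delta_S(A)$ denotes the least $j\geq1$ with $A^+\subseteq S[j]$. Let $\cA(S)$ be the set of blocks watched by $S$. We will use three facts.

\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} \emph{If $A\in\cP_{k-1}$ meets $S\in\cP_k$, then $S$ watches $A$ and $\delta_S(A)=1$.} This is because $A^+$ has diameter at most $3\rho_k$.
\item\label{W2} \emph{Each $A\in\cP_{k-1}$ is watched by at most $s_k^a$ blocks.} Indeed, for any $y\in A$, all these blocks meet $B(y,s_k)$.
\item\label{W3} \emph{Each $S\in\cP_k$ satisfies $\ln|\cA(S)|\leq s_k^{a+1}$.} Indeed, the members of $\cA(S)$ are disjoint nonempty subsets of a ball of radius $2s_k^a$, so there are at most $(\Delta+1)^{2s_k^a}$ of them.
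\end{enumerate}

The process runs in discrete time $t=1,2,\ldots$ and maintains the following data for each $k\geq1$:
\begin{itemize}
\item a partial coloring of $V(G)$, called the \emph{level $k$ coloring}, which is initially empty;
\item a \emph{counter} $i(A)\in\{0,\ldots,c-1\}$ for each $A\in\cP_{k-1}$, initially $0$;
\item a real number $Z(S,A)$ for each $S\in\cP_k$ and $A\in\cA(S)$, initially $0$.
\end{itemize}
To \emph{fire} a block $S\in\cP_k$ at time $t$ means to do the following.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Apply Lemma~\ref{lemma:radius} with
\[
K=K_k,\quad \cA=\cA(S),\quad \delta=\delta_S,\quad u(A)=K_k^{\,i(A)-c},\quad w(A)=e^{Z(S,A)}.
\]
Take the least $j$ satisfying \eqref{eq:radius}, and add $z_j(A)$ to $Z(S,A)$ for each $A\in\cA(S)$.
\item\label{F2} In the level $k$ coloring, paint all vertices of $S[j]$ with the new color $(S,t)$, overwriting their earlier colors.
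\item\label{F3} Update the counters of the blocks $A\in\cA(S)$. If $\delta_S(A)\leq j$, set $i(A)$ to $0$; we say that $A$ is \emph{cleared}. If $\delta_S(A)=j+1$, increase $i(A)$ by $1$; we say that $A$ is \emph{grazed}. If this makes $i(A)$ equal to $c$, we say that $A$ \emph{overflows}, and we set $i(A)$ back to $0$.
\end{enumerate}

The counters keep track of the colors in the following sense.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} \emph{If the firing clears $A\in\cP_{k-1}$, then it paints all of $A^+$ with one color.} This is immediate from the definition of $\delta_S$.
\item\label{C2} \emph{If the firing paints some vertex of $A^+$, then it clears or grazes $A$.} Indeed, $A^+$ meets $S[j]$ and has diameter at most $3\rho_k$, so $A^+\subseteq S[j+1]$.
\end{enumerate}

It remains to say when the blocks fire. For each $k\geq1$, split $\cP_k$ into finitely many Borel classes $\cP_{k,1},\ldots,\cP_{k,m_k}$ so that distinct blocks in one class are at distance greater than $2s_k$. This is possible because the graph on $\cP_k$ joining blocks at distance at most $2s_k$ has bounded degree. Blocks in one class paint disjoint sets and watch disjoint families of blocks, so they can be fired simultaneously.

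For a Borel family $\cS\subseteq\cP_k$, define a procedure $\Run(k,\cS)$ by recursion on $k\geq1$:
\begin{quote}
For $m=1,\ldots,m_k$ in turn, do the following. Use one time step to fire all blocks in $\cS\cap\cP_{k,m}$. If $k\geq2$, let $\cO\subseteq\cP_{k-1}$ be the family of blocks that overflowed in this step, and execute $\Run(k-1,\cO)$.
\end{quote}
The procedure takes a finite positive number of time steps, which depends only on $k$. The whole process is
\[
\Run(1,\cP_1),\quad\Run(2,\cP_2),\quad\Run(3,\cP_3),\quad\ldots
\]
Thus a block of level $k\geq1$ fires once during the $k$-th of these calls, and once more after each of its overflows. It does not fire before time $k$. By induction on time, the state of the process is always Borel.

\subsection{Each block fires finitely often}

\begin{lemma}\label{lemma:finite}
For $k\geq1$, each block of level $k$ fires at most $N_k=s_{k+1}^{2a+2}$ times.
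\end{lemma}
\begin{proof}
The constant $c$ was chosen so that
\begin{equation}\label{eq:choice}
N_k=s_{k-1}^{(2a+2)b^2}=K_k^{\,c}.
\end{equation}
Stop the process at an arbitrary finite time. It suffices to prove the bound for the stopped process. The bound holds for all large $k$, since those levels have not fired yet. Arguing by downward induction, we assume it for some $k\geq2$ and prove it for $k-1$. Write $K=K_k$.

Let $S\in\cP_k$. The sum $\sum_{A\in\cA(S)}e^{Z(S,A)}$ starts at $|\cA(S)|$ and changes only when $S$ fires. By \ref{F1}, each firing multiplies it by at most $1+K^{-c}$. By \eqref{eq:choice}, the sum therefore never exceeds $e\,|\cA(S)|$. Using \ref{W3}, we get
\begin{equation}\label{eq:account}
Z(S,A)\leq s_k^{a+1}+1\qquad\text{for all }A\in\cA(S).
\end{equation}

Now fix $A\in\cP_{k-1}$ and consider the quantity
\[
\Phi=(\text{number of overflows of $A$ so far})+K^{i(A)-c}.
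\]
Initially $\Phi\leq1$, and $\Phi$ changes only when a block $S$ that watches $A$ fires. We claim that such a firing increases $\Phi$ by at most $z+K^{-c}$, where $z$ is the amount it adds to $Z(S,A)$. Let $u$ be the value of $K^{i(A)-c}$ just before the firing. There are four cases.
\begin{itemize}
\item If $A$ is cleared, then $z=-u$ and $\Phi$ changes by $K^{-c}-u$.
\item If $A$ is grazed and does not overflow, then $z=Ku$ and $\Phi$ changes by $(K-1)u$.
\item If $A$ overflows, then $u=1/K$ and $z=1$, and $\Phi$ changes by $1+K^{-c}-u$.
\item Otherwise, $z=0$ and $\Phi$ does not change.
\end{itemize}
The claim holds in each case. Sum it over all firings, and apply \ref{W2}, \eqref{eq:choice}, and \eqref{eq:account}. At the stopping time, we obtain
\[
\Phi\leq1+\sum_{S\text{ watches }A}\big(Z(S,A)+N_kK^{-c}\big)\leq1+s_k^a\big(s_k^{a+1}+2\big).
\]
Hence $A$ has fired at most $1+\Phi\leq s_k^{2a+2}=N_{k-1}$ times.
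\end{proof}

\subsection{The last firing}

We can now finish the proof of the key lemma.

\begin{proof}[Proof of Lemma~\ref{lemma:key}]
Fix $k\geq1$. A vertex $x$ can be painted at level $k$ only by the finitely many blocks that meet $B(x,s_k)$. By Lemma~\ref{lemma:finite}, it is painted finitely many times. It is painted at least once, when its own block fires. Thus every vertex has a final color at level $k$. Let $\cQ_k$ be the partition of $V(G)$ into final color classes. This partition is Borel. The class of color $(S,t)$ is contained in $B(S,s_k)$, so its diameter is at most $s_k^a+2s_k\leq D_k$. This proves \ref{key:diam}, and \ref{key:scales} was noted above.

To prove \ref{key:io}, fix $x\in V(G)$. For $k\geq1$, let $S_k$ be the block of level $k$ containing $x$, and let $t_k$ be the last time that $S_k$ fires. Since $t_k\geq k$, the sequence $(t_k)$ is unbounded. Hence
\[
t_{k-1}<t_k\qquad\text{for infinitely many }k\geq2.
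\]
Fix such a $k$ and write $A=S_{k-1}$. As $B(x,\rho_k)\subseteq A^+$, it is enough to show that $A^+$ meets at most $c$ members of $\cQ_k$.

The blocks $A$ and $S_k$ both contain $x$. By \ref{W1}, $A$ is cleared at time $t_k$. By \ref{W2} and Lemma~\ref{lemma:finite}, there is a last time $t\geq t_k$ at which $A$ is cleared. Immediately after time $t$, we have $i(A)=0$, and by \ref{C1} the set $A^+$ has a single color at level $k$.

The block $A$ does not overflow after time $t$, since it would then fire at a time later than $t\geq t_k>t_{k-1}$. Therefore $A$ is grazed at most $c-1$ times after time $t$. By \ref{C2}, these are the only later firings of level $k$ that paint a vertex of $A^+$, and each of them introduces one color. So at most $c$ final colors appear on $A^+$.
\end{proof}

\section{Proofs of Corollaries~\ref{corl:growth} and~\ref{corl:groups}}\label{sec:corl}

\subsection{Ball carving}

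Corollary~\ref{corl:growth} follows at once from Theorem~\ref{theo:main} and the next lemma. For fixed $n$, the lemma is a consequence of \cite[Theorem D]{GMRS}. We also need the dependence on $n$, so we include a proof. It uses the ball carving technique of \cite{AP,LS}, whose deterministic Borel form appears in \cite{GMRS}.

\begin{lemma}\label{lemma:carve}
For each $\gamma\in(0,1)$, there is an integer $a$ with the following property. Let $n\geq1$, and let $H$ be a Borel graph with $|B_H(x,r)|\leq\exp(nr^\gamma)$ for all $x\in V(H)$ and $r\geq1$. Then $H$ has an $(s,(ns)^a)$-decomposition for every integer $s\geq2$.
\end{lemma}
\begin{proof}
Put $p=1/(1-\gamma)$, $J=\lceil(4ns)^p\rceil$, and $D=2sJ$. Then $nD^\gamma\leq2nsJ^\gamma\leq J/2$, so balls of radius $D$ have fewer than $2^J$ vertices. Fix a Borel proper coloring of $H^{4D}$ with finitely many colors.

We first describe one \emph{round}, applied to a Borel set $U\subseteq V(H)$. Start with $U'=U$ and process the colors one at a time. For each $z\in U'$ of the current color, take the least $j\geq0$ such that the sets
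\[
C=B(z,2sj)\cap U'\qquad\text{and}\qquad C^*=B(z,2s(j+1))\cap U'
\]
satisfy $|C^*|\leq2|C|$. By the bound on the size of balls, $j<J$, so $C^*\subseteq B(z,D)$. Remove all these sets $C^*$ from $U'$ and go on to the next color.

At the end, the sets $C^*$ partition $U$. Let $\cC$ be the family of the sets $C$. Its members have diameter at most $2D$, and their pairwise distances exceed $2s$. For sets of one color, this holds because their centers are more than $4D$ apart. For sets of different colors, it holds because the later set avoids the earlier set's $C^*$.

Apply a round to $U=V(H)$, replace $U$ by $U\setminus\bigcup\cC$, and repeat. Let $R=(8nD)^p$. We claim that $U$ is empty after $q=\lceil8R\rceil$ rounds. Fix $x\in V(H)$, give each vertex $y$ the weight $\omega(y)=\exp(-\dist(x,y)/(4D))$, and extend $\omega$ additively to sets. Since $nr^\gamma\leq R+r/(8D)$ for all $r\geq0$,
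\[
\omega(V(H))\leq\sum_{r=0}^\infty\exp\Big(nr^\gamma-\frac r{4D}\Big)\leq e^R(8D+1)\leq e^{2R}.
\]
On each set $C^*$, the weights differ by a factor of at most $e^{1/2}<2$, so $\omega(C)\geq\omega(C^*)/4$. Each round therefore multiplies $\omega(U)$ by at most $3/4$. After $q$ rounds, $\omega(U)\leq(3/4)^qe^{2R}<1=\omega(x)$, so $x\notin U$. This proves the claim.

The families $\cC$ from the $q$ rounds together form a Borel partition of $V(H)$ into sets of diameter at most $2D$. A ball of radius $s$ meets at most one set from each round. Finally, since $ns\geq2$, both $2D$ and $q$ are at most $(ns)^a$ for some $a$ depending only on $\gamma$.
\end{proof}

\subsection{Extensions of nilpotent groups}

We need a growth bound for nilpotent groups that is uniform in the number of generators.

\begin{lemma}\label{lemma:nilpotent}
Suppose that a nilpotent group of class at most $\nu$ is generated by $p$ elements. Then its ball of radius $r\geq1$ has at most $\exp(n\sqrt r)$ elements, where $n=(2\nu+2)(p+1)^\nu$.
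\end{lemma}
\begin{proof}
We may assume that the group is free nilpotent of class $\nu$ on generators $x_1,\ldots,x_p$. By a theorem of Magnus \cite[Chapter 5]{MKS}, the map $x_i\mapsto1+X_i$ embeds it into the unit group of the ring of integer polynomials in noncommuting variables $X_1,\ldots,X_p$, truncated above degree $\nu$. Here $x_i^{-1}$ is sent to $1-X_i+X_i^2-\cdots$. In the image of a word of length at most $r$, a monomial of degree $j\leq\nu$ has a coefficient of absolute value at most $\binom{r+j-1}{j}\leq r^\nu$. There are at most $(p+1)^\nu$ monomials. The ball therefore has at most $(2r^\nu+1)^{(p+1)^\nu}\leq\exp(n\sqrt r)$ elements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corl:groups}]
Let $G$ be the Schreier graph of a Borel action of $\Gamma$ on $X$ with respect to a finite symmetric generating set $\Sigma$. Fix $s\geq2$. Below, the constants implicit in $s^{O(1)}$ do not depend on $s$.

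From each coset of $N$ that contains an element of word length at most $s$, choose one such element, taking the identity for $N$ itself. Let $F$ be the set of chosen elements. Since $\Gamma/N$ has polynomial growth, $|F|\leq s^{O(1)}$. Define
\[
\Lambda=N\cap\{f\sigma(f')^{-1}:f,f'\in F,\ \sigma\in\Sigma\}.
\]
This is a symmetric subset of $N$ of size at most $s^{O(1)}$, and its elements have word length at most $2s+1$. Let $H$ be the Schreier graph of the action of $\langle\Lambda\rangle$ on $X$ with respect to $\Lambda$. By Lemma~\ref{lemma:nilpotent}, $H$ satisfies the hypothesis of Lemma~\ref{lemma:carve} with $\gamma=1/2$ and $n\leq s^{O(1)}$. Hence $H$ has an $(s,t)$-decomposition $\cP$ with $t\leq s^{O(1)}$.

The members of $\cP$ have diameter at most $(2s+1)t$ in $G$. Consider $g=\sigma_1\cdots\sigma_\ell$ with $\sigma_i\in\Sigma$ and $\ell\leq s$. Let $f_i\in F$ represent the coset $N\sigma_1\cdots\sigma_i$, so that $f_0$ is the identity. Then $h_i=f_{i-1}\sigma_if_i^{-1}$ belongs to $\Lambda$, and $g=h_1\cdots h_\ell f_\ell$. It follows that
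\[
B_G(x,s)\subseteq\bigcup_{f\in F}B_H(f\cdot x,s)\qquad\text{for all }x\in X.
\]
Thus $B_G(x,s)$ meets at most $|F|t$ members of $\cP$. This shows that $G$ is polynomially decomposable, and Theorem~\ref{theo:main} applies.

If $\Gamma$ is metabelian, we may take $N=[\Gamma,\Gamma]$. If $\Gamma$ is a finitely generated amenable linear group, then it is virtually solvable by the Tits alternative \cite{Tits}. By Mal'cev's theorem \cite[Chapter 3]{Wehrfritz}, it then has a normal subgroup $\Gamma_0$ of finite index such that $N=[\Gamma_0,\Gamma_0]$ is nilpotent. The quotient $\Gamma/N$ is finitely generated and virtually abelian, so it has polynomial growth.
\end{proof}

\section{Further remarks}\label{sec:further}

In Lemma~\ref{lemma:key}\ref{key:io}, ``infinitely many'' cannot be replaced by ``all but finitely many.'' The next proposition shows this for any free minimal action of Grigorchuk's group or of $\Z\wr\Z$ on a compact metric space.

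\begin{prop}
Let $G$ be the Schreier graph of a free minimal action of a finitely generated group $\Gamma$ by homeomorphisms of a nonempty compact metric space $X$. Let $\rho_k\to\infty$, and for each $k$ let $\cQ_k$ be a Borel partition of $X$ into sets of uniformly bounded diameter in $G$. Suppose that for every $x\in X$ and all but finitely many $k$, the ball $B_G(x,\rho_k)$ meets at most $c$ members of $\cQ_k$. Then $\Gamma$ has asymptotic dimension less than $c$.
\end{prop}
\begin{proof}
Let $Y_n$ be the Borel set of points for which the bound holds for all $k\geq n$. Some $Y_n$ is comeager in a nonempty open set. By minimality and compactness, finitely many translates of $Y_n$ cover a comeager set, and hence they cover an entire orbit. So there is $R$ such that every point of this orbit is within distance $R$ of $Y_n$. For all large $k$, every ball of radius $\rho_k-R$ in this orbit meets at most $c$ members of $\cQ_k$. The orbit is isometric to $\Gamma$, so the characterization of asymptotic dimension by multiplicities of covers \cite[\S2]{Dimension} gives the result.
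\end{proof}

We conclude with the limits of the argument. The polynomial bounds are essential in \eqref{eq:choice}. There, the bound on how often a block of level $k$ fires is a fixed power of $K_k$, and the exponent is the constant $c$ of the key lemma. For a growth bound such as $\exp(r/\log r)$, our estimates would force $c$ to depend on $k$, and the pigeonhole step in the proof of Theorem~\ref{theo:main} would fail. Whether every Borel graph of subexponential growth has toast, or even finite asymptotic separation index, remains open. Also, $c$ depends on the exponent $a$, so our proof does not apply to arbitrary increasing unions of polynomially decomposable graphs.

\end{document}
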